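\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[body={15.5cm,22cm}]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}
\theoremstyle{definition}
\newtheorem*{Def*}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\scal}[1]{\langle#1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Localization without monotonicity or regularity]{Localization near fluctuation boundaries without monotonicity or regularity of the disorder}
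\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators on $\Z^d$, $d\ge2$, whose potential is an arbitrary continuous finite range function of i.i.d.\ variables with an arbitrary compactly supported law. We prove Anderson and dynamical localization near the bottom of the spectrum whenever it is a fluctuation boundary. This covers every sign-changing alloy type model of finite range with Bernoulli couplings, at any strength of the disorder.
\end{abstract}
\maketitle

\section*{Introduction}

Boutet de Monvel, Lenz and Stollmann \cite{BLS} showed that mobility of the ground state energy gives an uncertainty principle, and with it a Wegner estimate. To deduce localization they need three more things: a potential that is monotone in the random variables, a modulus of continuity for their distribution, and an initial length scale estimate. None of these is part of the physical notion of a fluctuation boundary. We show here that, for stationary potentials of finite range on the lattice, mobility of the ground state energy is enough.

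Our operators are $H_\omega=-\Delta+V_\omega$ on $\ell^2(\Z^d)$, $d\ge2$, where $V_\omega(x)$ is a continuous function of the i.i.d.\ variables $\omega_j$ near $x$. Let $E_0$ be the bottom of the spectrum and $N$ the integrated density of states (IDS). The main result, Theorem \ref{thm.loc}, amounts to the following alternative:
\begin{quote}
\emph{Either $N(E_0+\eps)\ge c\,\eps^{d/2}$ for all small $\eps$, as for a periodic operator, or $H_\omega$ is exponentially and dynamically localized near $E_0$.}
\end{quote}
The second case always occurs for
\begin{equation}\label{eq.alloy}
V_\omega(x)=\sum_{j\in\Z^d}v_j(x-j),
\end{equation}
where the $v_j$ are i.i.d.\ nondeterministic functions that are uniformly bounded and supported in a fixed finite set. Examples are $v_j=\omega_jv$ with $v$ of any sign and Bernoulli $\omega_j$, mixtures of several kinds of atoms, and displacements $v_j=v(\cdot-\omega_j)$.

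Earlier work in dimension $d\ge2$ removes either regularity or monotonicity. Singular distributions were treated in the continuum by Bourgain and Kenig \cite{BK} and by Germinet and Klein \cite{GK}. For i.i.d.\ potentials on the lattice this was done by Ding and Smart \cite{DS} for $d=2$, by Li and Zhang \cite{LZ} for $d=3$, and recently by Li, Liu and Zhang \cite{LLZ} for all $d\ge2$. These models are monotone. Non-monotone models were treated, among others, in \cite{Kl,Bo,CE,Kr,KLNS,ESS}, with regular distributions and with the help of symmetry or of a large or small parameter. Klopp and Nakamura \cite{KN} found an alternative between Lifshitz tails and van Hove behaviour for reflection symmetric continuum models. We know of no localization result for $d\ge2$ that covers general non-monotone potentials of finite range with discrete randomness.

The difficulty is that a local change of $\omega$ shifts an eigenvalue by an indefinite quadratic form in the eigenfunction. All these forms might vanish at the same solution, which we then call \emph{transparent}. In Section 1 we show that at a fluctuation boundary transparent solutions can only have finitely many exponential growth vectors. The proof lets two distant defects interact.

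Section 2 draws two conclusions. The first is an uncertainty principle
\[
H_\omega-E_0\ge c\,\chi_{O(\omega)},
\]
where $O(\omega)$ is the set of places at which a certain finite pattern occurs. It supplies the initial estimate. The second says that a local change can be detected by a solution near any of its peaks.

In Section 3 we turn this into a Wegner type estimate. We count the solutions that decay away from a resonant region and show that each new shell of randomness has a fair chance to lower the count. Related successive trials, based on weak lower bounds for eigenfunctions, appear for monotone models in \cite{Im,LSZ}. Localization is deduced in Section 4.

\section{Fluctuation boundaries and transparent solutions}

Let $Q_r(x)$ be the lattice cube with center $x$ and sidelength $2r$, and $Q_r=Q_r(0)$. We assume the following throughout.
\begin{enumerate}[{(A}1)]
\item $d\ge2$, and the $\omega_j$, $j\in\Z^d$, are i.i.d.\ with values in a compact metric space $S$, which is the support of their law.
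\item $V_\omega(x)=F\bigl((\omega_{x+j})_{j\in Q_\rho}\bigr)$ with a continuous $F\colon S^{Q_\rho}\to\R$.
\end{enumerate}
Here $-\Delta\ge0$ is the nearest neighbour Laplacian. The number $E_0=\inf_\omega\inf\sigma(H_\omega)$ is the bottom of the almost sure spectrum. We call it a \emph{fluctuation boundary} if the following holds.
\begin{enumerate}
\item[(A3)] There is a configuration $\omega^*$ with $\inf\sigma(H_{\omega^*})>E_0$ that is periodic under a lattice $\Gamma=q_1\Z\times\dots\times q_d\Z$ with pairwise coprime $q_i$.
\end{enumerate}
For constant $\omega^*$ this is the analogue of the weak fluctuation boundary of \cite{BLS}. Corollary \ref{cor.ids} expresses (A3) in terms of the IDS.

In the proofs we normalize $E_0=0$. Functions are real, and $\scal{u,v}=\sum_xu(x)v(x)$. We use three elementary facts.

First, positive supersolutions satisfy Harnack's inequality: their values at neighbouring sites are comparable. Second, if $\varphi>0$ and $H_\omega\varphi=0$, then for finitely supported $f$
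\begin{equation}\label{eq.gsr}
\scal{f,H_\omega f}=\sum_{\text{edges }\{x,y\}}\varphi(x)\varphi(y)\Bigl(\frac{f(x)}{\varphi(x)}-\frac{f(y)}{\varphi(y)}\Bigr)^2 .
\end{equation}
Such a $\varphi$ exists for every $\omega$, since $H_\omega\ge0$.

Third, the equation $H_\omega g=f$ can be solved recursively along a coordinate axis. Put $\mathcal C=\{x:x_1\ge|x_2|+\dots+|x_d|\}$. If $g$ has finite support, then
\begin{equation}\label{eq.march}
\begin{gathered}
g(y)\text{ is a linear combination of the values of $f$ on }y+e_1+\mathcal C,\\
\text{and also of the values of $f$ on }y-e_1-\mathcal C .
\end{gathered}
\end{equation}
The same holds for the other axes. In particular, $g$ is supported in every cube that contains $\supp f$.

Now assume (A3), and put $H=H_{\omega^*}$ and $G=H^{-1}$. For the rest of this section a \emph{solution} is a solution of $Hu=0$ on $\Z^d$. We recall the standard description of positive solutions, cf.\ \cite{Ag}.

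For $\kappa\in\R^d$ the Perron--Frobenius theorem gives a unique pair $\lambda(\kappa)$, $\psi_\kappa>0$ such that $H\psi_\kappa=\lambda(\kappa)\psi_\kappa$, $\psi_\kappa(0)=1$, and $e^{-\kappa\cdot x}\psi_\kappa$ is $\Gamma$-periodic. Both are analytic in $\kappa$. The function $\lambda$ is even and concave, it tends to $-\infty$, and $\lambda(0)=\inf\sigma(H)>0$. Thus $\cK=\{\lambda\ge0\}$ is a symmetric convex body. Its boundary $\Xi$ is an analytic hypersurface on which $\nabla\lambda\ne0$, and $\Xi$ is connected because $d\ge2$.

By Harnack's inequality, an extremal nonnegative solution is proportional to its $\Gamma$-translates. By Choquet's theorem, every nonnegative solution is therefore of the form
\begin{equation}\label{eq.rep}
u=\int_\Xi\psi_\kappa\,dm(\kappa),\qquad m\ge0 .
\end{equation}
In particular, a solution that is $O(e^{\kappa\cdot x})$ with $\kappa\in\Xi$ is a multiple of $\psi_\kappa$. To see this, add a multiple of $\psi_\kappa$ to make it positive.

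Parts (a) and (b) of the next lemma are weak forms of the Ney--Spitzer asymptotics \cite{NS}. Part (c) is the argument of Kuchment and Vainberg \cite{KV}.

\begin{lem}\label{lem.green}
\begin{enumerate}[\upshape(a)]
\item $G(x,y)u(y)/u(x)\to0$ as $|x-y|\to\infty$, uniformly over all positive solutions $u$.
\item For $\kappa\in\Xi$ there are $z_n\in\Gamma$, tending to infinity in the direction of the outer normal $\mathbf n(\kappa)$ of $\cK$, such that
\[
g_n:=G(0,z_n)=e^{-\kappa\cdot z_n+o(|z_n|)},\qquad G(x,y+z_n)/g_n\to\psi_\kappa(x)\psi_{-\kappa}(y).
\]
\item If $f$ has finite support and $\scal{f,\psi_\kappa}=0$ for all $\kappa\in\Xi$, then $Gf$ has finite support.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For $\kappa\in\Xi$ and $a\in\R$, the bounded function $w=\min(\psi_\kappa,e^a\psi_0)$ satisfies $Hw\ge0$. Where $w=e^a\psi_0$ it even satisfies $Hw\ge\lambda(0)e^a\psi_0$. From $GHw(0)=w(0)\le1$ we get
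\[
\sum_{\kappa\cdot y\ge a}G(0,y)\le Ce^{-a}.
\]
Let $\kappa_n\to\kappa$ in $\Xi$ and $z_n\to\infty$ in $\Gamma$. The functions $e^{\kappa_n\cdot z_n}G(0,z_n+\cdot)$ are then locally bounded. Each of their limits is a nonnegative solution that is summable on $\{\kappa\cdot y>0\}$. For $d\ge2$ no exponential is summable on a half space, so the limit vanishes by \eqref{eq.rep}. By periodicity and Harnack's inequality this proves (a) for $u=\psi_\kappa$, uniformly in $\kappa$. The general case follows from \eqref{eq.rep}.

(b) The function $a(z)=G(0,z)e^{\kappa\cdot z}$ is bounded on $\Gamma$. It is not summable. Otherwise $w=G\psi_\kappa$ would solve $Hw=\psi_\kappa$ with $e^{-\kappa\cdot x}w$ periodic, and pairing with $\psi_{-\kappa}$ over a period cell would give $\sum\psi_\kappa\psi_{-\kappa}=0$.

Hence there is $z$ with $|z|\ge n^3$ and $a(z)\ge e^{-|z|/n^3}$. As long as possible, make a step of length at most $n$ that increases $a$ by a factor $1+1/n$. Since $a$ is bounded, this ends at a point $z_n$ with $|z_n-z|=O(|z|/n)$. This gives the formula for $g_n$. By (a), $\kappa'\cdot z_n\le\kappa\cdot z_n+o(|z_n|)$ for all $\kappa'\in\Xi$, which gives the direction.

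Let $M(x,y)$ be a limit of $G(x,y+z_n)/g_n$. It is a positive solution in each variable and is invariant under simultaneous $\Gamma$-translations. Also $M(0,0)=1$ and $M(0,z)\le e^{-\kappa\cdot z}$ on $\Gamma$. Thus $M(x,y)\le Ce^{\kappa\cdot(x-y)}$, which identifies $M$.

(c) The Floquet transform turns $H$ into a matrix $H(\zeta)$ of Laurent polynomials in the multipliers $\zeta\in(\mathbb C\setminus\{0\})^d$. We use the following theorem of W.~Liu \cite{Liu}. For coprime periods, the zero set of $\det(H(\zeta)-E)$ is irreducible for every $E$ if $d\ge3$. If $d=2$ it is irreducible for every $E$ other than the mean of the diagonal entries of $H$. That mean is positive here, so $P=\det H(\zeta)$ has an irreducible zero set.

The points $\zeta=(e^{q_i\kappa_i})_i$, $\kappa\in\Xi$, form a hypersurface of $\R^d$ on which $P=0$ and $\nabla P\ne0$. Hence they are Zariski dense in $\{P=0\}$, and $P$ has no repeated factor. At these points $\operatorname{adj}H(\zeta)$ has rank one, and $\operatorname{adj}H(\zeta)\hat f(\zeta)$ is proportional to $\scal{f,\psi_{-\kappa}}=0$. So $P$ divides $\operatorname{adj}H\cdot\hat f$, and the transform of $Gf$ is a Laurent polynomial.
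\end{proof}

A \emph{defect} is a configuration $A$ that differs from $\omega^*$ at finitely many sites. We write $W_A=V_A-V_{\omega^*}$. Distant $\Gamma$-translates of defects can be combined into a single defect, and their potentials $W$ then add.

\begin{lem}\label{lem.inv}
$H_A$ is invertible for every defect $A$.
\end{lem}

\begin{proof}
Otherwise $H_A\varphi=0$ for some positive $\varphi\in\ell^2$. Let $Q$ be a cube containing $\supp W_A$. Choose $z\in\Gamma$ so large that $\varphi'=\varphi(\cdot-z)$ is smaller than $\varphi$ on $Q$ and larger than $\varphi$ on $Q+z$. Let $B$ consist of $A$ and its translate by $z$.

Then $u=\max(\varphi,\varphi')$ satisfies $H_Bu\le0$. As $H_B\ge0$ and $0<u\in\ell^2$, we get $H_Bu=0$. If $u=\varphi$ at a site outside $Q+z$, this equation forces $u=\varphi$ at all its neighbours. Starting in $Q$ we reach $Q+z$ in this way, a contradiction.
\end{proof}

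For a solution $\psi$ we can now put
\[
T_A=W_A-W_AH_A^{-1}W_A,\qquad \psi^A=\psi-H_A^{-1}W_A\psi=\psi-GT_A\psi .
\]
Then $H_A\psi^A=0$ and $W_A\psi^A=T_A\psi$. Moreover, $\psi$ is positive if and only if $\psi^A$ is. Indeed, if one of them is positive, the negative part of the other is a subsolution in $\ell^2$ and hence zero.

\begin{Def*}
A solution $\psi$ is \emph{transparent} if $\scal{\psi,T_A\psi}=0$ for all defects $A$.
\end{Def*}

\begin{thm}\label{thm.transp}
Assume \emph{(A1)--(A3)}. The set of $k\in\R^d$ for which there is a nonzero transparent solution $\psi=O(e^{k\cdot x})$ is finite and disjoint from $\cK$.
\end{thm}

\begin{proof}
Let $\cN$ be the space of solutions $\psi$ with $\scal{T_A\psi,\psi_\kappa}=0$ for all defects $A$ and all $\kappa\in\Xi$. It is invariant under $\Gamma$.

\emph{Step 1: $\psi_k\notin\cN$ for $k\in\Xi$.} Let $\psi\in\cN$. By Lemma \ref{lem.green}(c), $\psi^A-\psi$ has finite support. If $A$ and $A'$ differ only at $j$, then \eqref{eq.march} shows that $\psi^A-\psi^{A'}$ vanishes outside $Q_\rho(j)$. So $\psi^A(x)$ depends only on the restriction of $A$ to $Q_\rho(x)$. This defines $\psi^\omega$ for every configuration $\omega$, and $H_\omega\psi^\omega=0$.

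Suppose $\psi=\psi_k$. Then $e^{-k\cdot x}\psi^\omega(x)$ is a positive continuous function of $x$ modulo $\Gamma$ and of the variables in $Q_\rho(x)$. It is therefore bounded above and below. Choose $i$ with $k_i\ne0$ and write $f=g\psi^\omega$. By \eqref{eq.gsr},
\[
\scal{f,H_\omega f}\ge c\norm{e^{k\cdot x}(g(\cdot+e_i)-g)}^2\ge c(e^{-k_i}-1)^2\norm{e^{k\cdot x}g}^2\ge c'\norm f^2
\]
for all $\omega$. This contradicts $E_0=0$.

\emph{Step 2: $\dim\cN<\infty$.} Fix a constant configuration $\omega$. The map $\psi\mapsto\psi^\omega$ is injective on $\cN$. Indeed, suppose $\psi^\omega=0$, and let $\omega'$ equal $\omega^*$ on a large cube and $\omega$ elsewhere. Then $\psi^{\omega'}$ has finite support, so it vanishes by \eqref{eq.march}. But it equals $\psi$ well inside the cube.

By (A3), $F$ is not constant. So there is a finite modification $\omega'$ of $\omega$ with $W=V_{\omega'}-V_\omega\ne0$, and we may translate it by any vector of $\Z^d$. The function $g=\psi^{\omega'}-\psi^\omega$ has finite support, and $H_{\omega'}g=-W\psi^\omega$.

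Given $x\ne0$, put $v=x/|x|_2$. By symmetry we may suppose that $v_1=\max_i|v_i|$, so that $v\cdot\mathcal C\ge0$. Translate $\omega'$ so that $x$ maximizes $v\cdot y$ over $y\in\supp W$. By the first half of \eqref{eq.march}, $g(y)=0$ unless $v\cdot y\le v\cdot x-v_1$. By the second half, every value of $g$ is then a linear combination of the values $\psi^\omega(y)$ with $y\in\supp W$ and $v\cdot y\le v\cdot x-2v_1$. The same is true of $\psi^\omega(x)=-H_{\omega'}g(x)/W(x)$. For large $|x|_2$ all these $y$ satisfy $|y|_2<|x|_2$. Hence $\psi^\omega$ is determined by its values in a fixed ball.

\emph{Step 3: two defects.} Let $\psi$ be transparent. Combine a defect $A$ with the translate of a defect $B$ by a large $z\in\Gamma$, and let $\Psi$ be the corresponding perturbation of $\psi$. Put $\psi^z=\psi(\cdot+z)$, $f_1=W_A\Psi$ and $f_2=W_B\Psi(\cdot+z)$. Let $\cG$ be the matrix $G(x,y+z)$ on a cube containing the supports of $W_A$ and $W_B$. Then
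\[
f_1=T_A(\psi-\cG f_2),\qquad f_2=T_B(\psi^z-\cG^*f_1).
\]
Transparency for the combined defect reads $\scal{\psi,f_1}+\scal{\psi^z,f_2}=0$. Together with transparency for its two parts this gives
\begin{equation}\label{eq.two}
\scal{T_A\psi,\cG f_2}+\scal{f_1,\cG T_B\psi^z}=0 .
\end{equation}
We take $z=z_n$ from Lemma \ref{lem.green}(b) and write $b(\kappa)=\scal{T_A\psi,\psi_\kappa}$. Suppose that $\psi\ne0$ and $\psi=O(e^{k\cdot x})$.

If $k\in\Xi$, we may assume $\psi=\psi_k$. Take $B=A$. By Lemma \ref{lem.green}(a), $e^{\pm k\cdot z}\cG\to0$, so $f_1$ and $e^{-k\cdot z}f_2$ tend to $T_A\psi$. Dividing \eqref{eq.two} by $g_ne^{k\cdot z_n}$ we get $b(\kappa)b(-\kappa)=0$. As $b$ is analytic and $\Xi$ is connected, $b\equiv0$. Thus $\psi_k\in\cN$, contrary to Step 1.

If $k$ is an interior point of $\cK$, let $s=\sup|\psi|/\psi_k$. The equation gives
\[
(2d+V_{\omega^*})|\psi|\le s\,(2d+V_{\omega^*}-\lambda(k))\psi_k .
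\]
Since $\lambda(k)>0$, this forces $s=0$, again a contradiction.

So $k\notin\cK$. The set of $\kappa\in\Xi$ with $(k+\kappa)\cdot\mathbf n(\kappa)<0$ is then open and nonempty. For such $\kappa$ we have $\psi^{z_n}=o(g_n)$ on finite sets. Hence $f_1\to T_A\psi$ and $f_2/g_n\to-b(\kappa)T_B\psi_{-\kappa}$. Dividing \eqref{eq.two} by $g_n^2$ yields
\[
b(\kappa)^2\scal{\psi_{-\kappa},T_B\psi_{-\kappa}}=0 .
\]
We have just seen that $\psi_{-\kappa}$ is not transparent, so $b(\kappa)=0$. By analyticity $b\equiv0$, and so $\psi\in\cN$.

By Step 2 the complex span of the $\Gamma$-translates of $\psi$ contains a joint eigenvector of the translations. Its multipliers have moduli $e^{q_ik_i}$. Since $\dim\cN<\infty$, only finitely many $k$ can occur.
\end{proof}

\section{An uncertainty principle and the effect of local changes}

A \emph{pattern} is a nonempty open set $\mathcal P\subset S^{Q_R}$. Its set of occurrences is
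\[
O(\omega)=\{x:(\omega_{x+j})_{j\in Q_R}\in\mathcal P\}.
\]

\begin{thm}\label{thm.up}
Assume \emph{(A1)--(A3)}. There are a pattern and a constant $c>0$ such that
\begin{equation}\label{eq.up}
H_\omega-E_0\ge c\,\chi_{O(\omega)}\qquad\text{for all }\omega. \tag{$\star$}
\end{equation}
\end{thm}

\begin{proof}
Let $\omega'$ be a finite modification of $\omega$, let $W=V_{\omega'}-V_\omega$, and let $g$ have finite support. Passing from $(\omega,\varphi)$ to $(\omega',\varphi+g)$ changes the energy by
\[
D(\omega,\varphi;\omega',g)=2\scal{g,H_\omega\varphi}+\scal{g,H_\omega g}+\scal{\varphi+g,W(\varphi+g)} .
\]
Call $\varphi$ \emph{optimal} for $\omega$ if $\varphi>0$, $H_\omega\varphi=0$, and $D\ge0$ for all such $\omega'$ and $g$. This property is preserved under nonzero pointwise limits of $(\omega,\varphi)$.

\emph{Step 1: some configuration has no optimal function.} Suppose that every configuration has one. For a defect $A$ and a positive solution $u$ of $Hu=0$, consider
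\[
J_A(g)=\scal{g,Hg}+\scal{u+g,W_A(u+g)},\qquad g\in\ell^2 .
\]
Its minimum is $\scal{u,T_Au}$, attained at $g_A=u^A-u$. Moreover
\[
D(A,u^A;A',g)=J_{A'}(g_A+g)-J_A(g_A).
\]
So if $u^A$ is optimal for $A$, then $A$ minimizes $\scal{u,T_Au}$ among all defects.

Let $A_1=\omega^*,A_2,\dots,A_m$ be defects. We will find $k\in\Xi$ such that $\psi_k^{A_i}$ is optimal for $A_i$ for every $i$. Then all the numbers $\scal{\psi_k,T_{A_i}\psi_k}$ are equal, and hence zero. By compactness of $\Xi$ some $\psi_k$ is then transparent, contrary to Theorem \ref{thm.transp}.

Let $R_n$ be a large multiple of $q_1\cdots q_d$. For each $z\in\{0,\dots,n\}^d$ place at $R_nz$ a copy of the defect $A_i$ with $i\equiv z_1$ modulo $m$. Let $W$ be the potential of this array and $\varphi$ an optimal function for it. Then $u=\varphi+GW\varphi$ is a positive solution, and we normalize $u(0)=1$. Put
\[
u_z=u(R_nz+\cdot)/u(R_nz),\qquad \varphi_z=\varphi(R_nz+\cdot)/u(R_nz).
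\]
We have $(1+GW_{A_i})\varphi_z=u_z+r_z$, where $r_z$ is the contribution of the other copies. Let $Q$ be a cube containing all $\supp W_{A_i}$. By Lemma \ref{lem.green}(a) we can choose $R_n$, independently of $u$, so that
\[
|r_z|\le n^{-1}\max_{z'}\max_Q|\varphi_{z'}|\quad\text{on }Q_n .
\]
The $u_z$ are locally bounded, and $1+GW_{A_i}$ has the inverse $1-H_{A_i}^{-1}W_{A_i}$ on $\ell^2(Q)$. So the $\varphi_z$ are bounded on $Q$, and $r_z\to0$. It therefore suffices to find, for each $i$, points $z=z(n)$ of type $i$ with $u_z\to\psi_k$, where $k$ is independent of $i$. Indeed, then $\varphi_z\to\psi_k^{A_i}$, and this limit is optimal for $A_i$.

Let $m_n$ be the probability measure representing $u$ in \eqref{eq.rep}, and let $s_n=nR_n$. The functions
\[
\Phi_n(x)=s_n^{-1}\log\int e^{s_n\kappa\cdot x}\,dm_n(\kappa)
\]
are convex and uniformly Lipschitz. Along a subsequence they converge locally uniformly to some $\Phi$. Let $x\in(0,1)^d$ be a point at which $\Phi$ is differentiable, and put $k=\nabla\Phi(x)$. Choose $z$ of type $i$ with $z/n\to x$. The probability measure $m_{n,z}$ representing $u_z$ satisfies
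\[
s_n^{-1}\log\int e^{s_n\theta\cdot(\kappa-k)}\,dm_{n,z}(\kappa)\longrightarrow\Phi(x+\theta)-\Phi(x)-\theta\cdot k=o(|\theta|).
\]
By Chebyshev's inequality, $m_{n,z}$ converges to the point mass at $k$. This finishes Step 1.

\emph{Step 2: the pattern.} Let $\omega^\circ$ have no optimal function. Let $\mathcal P_n$ consist of the configurations on $Q_n$ that are $1/n$-close to $\omega^\circ$ at every site. For some $n$ the following holds:
\begin{quote}
if $\omega|_{Q_n}\in\mathcal P_n$, $\varphi>0$ and $|H_\omega\varphi|\le\varphi/n$, then $D\le-\varphi(0)^2/n$ for some $\omega'$ that differs from $\omega$ only in $Q_n$ and some $g$ supported in $Q_n$.
\end{quote}
Otherwise, by Harnack's inequality, a limit of normalized counterexamples would be optimal for $\omega^\circ$. We take this $\mathcal P_n$ as our pattern.

It suffices to prove \eqref{eq.up} for $\omega$ with a large period, and we work on the corresponding torus. Let $c\le1/n$, and suppose that $H_\omega-c\chi_{O(\omega)}$ has ground state $\varphi>0$ with energy $e<0$. Then $e\ge-c$, so $|H_\omega\varphi|\le c\varphi$. Choose a maximal subset $O'\subset O(\omega)$ with mutual distances larger than $2(n+\rho+1)$ in the maximum norm. Make the above modification around every point of $O'$. The changes of energy add up, and the new operator is nonnegative. Hence
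\[
0\le\scal{\varphi,H_\omega\varphi}-n^{-1}\sum_{x\in O'}\varphi(x)^2 .
\]
For small $c$, Harnack's inequality bounds the right hand side by
\[
\scal{\varphi,(H_\omega-c\chi_{O(\omega)})\varphi}=e\norm\varphi^2<0,
\]
a contradiction.
\end{proof}

Let $H_{\omega,U}$ denote the restriction of $H_\omega$ to a finite set $U$. Join each site to a nearest occurrence by a path, and combine \eqref{eq.up} with \eqref{eq.gsr} and Harnack's inequality. For $r\ge1$ this gives
\begin{equation}\label{eq.gap}
H_{\omega,U}\ge e^{-Cr}\quad\text{if }\dist(x,O(\omega))\le r\text{ for all }x\in U .
\end{equation}
By independence,
\begin{equation}\label{eq.hole}
\prob\{\dist(x,O(\omega))>r\}\le Ce^{-cr^d}.
\end{equation}

\begin{cor}\label{cor.ids}
Under \emph{(A1)--(A2)}, assumption \emph{(A3)} is equivalent to
\[
\liminf_{\eps\downarrow0}\eps^{-d/2}N(E_0+\eps)=0 .
\]
\end{cor}

\begin{proof}
Assume (A3). By \eqref{eq.gap} and the min-max principle, the number of eigenvalues of $H_{\omega,U}$ below $e^{-Cr}$ is at most the number of $x\in U$ with $\dist(x,O(\omega))>r$. So \eqref{eq.hole} gives $N(\eps)\le C\exp(-c|\log\eps|^d)$.

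If (A3) fails, take a torus with pairwise coprime sides between $L$ and $2L$. Every configuration on it has ground state energy $0$. Cover the torus by a bounded number of overlapping cubes of side about $L/2$. By the IMS formula, one of them has an eigenvalue below $CL^{-2}$. A given cube therefore has such an eigenvalue with probability at least $c$. Hence $N(CL^{-2})\ge c'L^{-d}$.
\end{proof}

We now fix some choices for the rest of the paper. By \eqref{eq.up}, a periodic configuration in which the pattern occurs has positive ground state energy. So we may replace $\omega^*$ by such a configuration, with large pairwise coprime periods. Section 1 applies to the new $\omega^*$.

Choose $\xi_1,\dots,\xi_d\in\R^d$ very close to $e_1,\dots,e_d$, so that the lines $\R\xi_i$ avoid the finite set of Theorem \ref{thm.transp}. The vectors $\pm\xi_i$ are called \emph{directions}. From now on we use the norm $|x|=\max_i|\xi_i\cdot x|$, with lattice balls $B_r(x)$.

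Let $|E|\le1$, and let $(H_\omega-E)u=0$ at the neighbours of $x$. The equation at $x\pm e_i$ gives the well known \emph{cone property}, cf.\ \cite{LZ}: for each direction $\xi$ there is $y$ with
\begin{equation}\label{eq.cone}
|y-x|\le3,\qquad\xi\cdot(y-x)\ge\tfrac12,\qquad|u(y)|\ge c|u(x)| .
\end{equation}

Let $L_0$ be a large integer and $\gamma=L_0^{-1/1000}$. We say that $\omega$ is \emph{dense on $U$} if every site of $U$ lies within distance $c_0\log L_0$ of $O(\omega)$. Here $c_0$ is so small that \eqref{eq.gap} gives $H_{\omega,U}\ge\gamma$ even for twice this distance. For $0\le E\le\gamma/2$ the Combes--Thomas estimate then gives
\begin{equation}\label{eq.ct}
|(H_{\omega,U}-E)^{-1}(x,y)|\le4\gamma^{-1}e^{-2\gamma|x-y|}.
\end{equation}

\begin{Def*}
A site $x$ is an \emph{$(r,\eps)$-peak} of $\psi$ if $\psi(x)\ne0$ and, for some direction $\xi$,
\[
|\psi(y)|\le|\psi(x)|e^{\eps|y-x|}\quad\text{for all }y\in B_r(x)\text{ with }\xi\cdot(y-x)\ge0 .
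\]
\end{Def*}

\begin{lem}\label{lem.local}
For $L_0$ large there are $\delta_0,p_*>0$ with the following property. Let $0\le E\le\delta_0$, let $\omega$ be dense on a finite set $U\supset B_{L_0}(x_0)$, and let $(H_\omega-E)\psi=0$ on $U$. Suppose that $x_0$ is an $(L_0,\gamma)$-peak of $\psi$ with direction $\xi$. Let $\omega'$ arise from $\omega$ by resampling the variables in
\[
Z(x_0,\xi)=\{x\in B_{L_0/2}(x_0):\xi\cdot(x-x_0)\ge\sqrt{L_0}\}.
\]
Put $W=V_{\omega'}-V_\omega$ and $G'=(H_{\omega',U}-E)^{-1}$. Then, with probability at least $p_*$,
\begin{equation}\label{eq.move}
\norm{G'}\le L_0,\qquad|\scal{\psi,(W-WG'W)\psi}|\ge e^{-L_0}\psi(x_0)^2 .
\end{equation}
\end{lem}

\begin{proof}
We start with a consequence of Theorem \ref{thm.transp}. For every $a_0$ there is $R_0$ with the following property. Suppose that $|u(x_1)|=1$ and that, for some $|a|\le a_0$,
\begin{equation}\label{eq.touch}
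|u(x)|\le2e^{a\xi\cdot(x-x_1)}\quad\text{and}\quad|Hu(x)|\le1/R_0\qquad\text{on }B_{2R_0}(x_1).
\end{equation}
Then $|\scal{u,T_Au}|\ge1/R_0$ for some defect $A$ whose modified sites lie in $B_{R_0}(x_1)$. Indeed, a limit of counterexamples would be a nonzero transparent solution that is $O(e^{a\xi\cdot x})$.

Now let $x_0=0$, $\psi(0)=1$ and $h=\sqrt{L_0}$. Let $\omega^1$ equal $\omega^*$ on $Z=Z(0,\xi)$ and $\omega$ elsewhere, and let $W^1,G^1$ be the corresponding $W,G'$. Since the pattern occurs in $\omega^*$, the bound \eqref{eq.ct} holds for $G^1$. The function
\[
\psi^1=\psi-G^1W^1\psi
\]
solves $(H_{\omega^1}-E)\psi^1=0$ on $U$. The support of $W^1$ lies in the half ball $B^+=B_{L_0}(0)\cap\{\xi\cdot x\ge0\}$, at distance at least $h/2$ from $0$. Therefore
\[
|\psi^1(0)|\ge\tfrac12,\qquad|\psi^1(x)|\le C\gamma^{-d-1}e^{\gamma|x|}\quad\text{on }B^+ .
\]
By \eqref{eq.cone} there is $x\in B^+$ with $|\xi\cdot x-3h|\le3$ and $|\psi^1(x)|e^{-2\gamma|x|}\ge2e^{-C_0h}$. Here $C_0$ does not depend on $L_0$. Let $x_1$ maximize
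\[
|\psi^1(x)|\exp\bigl(-2C_0(\xi\cdot x-3h)^2/h-2\gamma|x|\bigr)
\]
over $B^+$. The maximum is at least $e^{-C_0h}$. Comparing with the upper bound for $\psi^1$, we find
\[
|\xi\cdot x_1-3h|\le h,\qquad|x_1|\le2C_0h/\gamma,\qquad|\psi^1(x_1)|\ge e^{-C_0h}.
\]
In particular $V_{\omega^1}=V_{\omega^*}$ on $B_{h/2}(x_1)$. Take $R_0$ for $a_0=4C_0$. For $L_0$ large and $\delta_0$ small, maximality shows that $u=\psi^1/\psi^1(x_1)$ satisfies \eqref{eq.touch}. Insert the resulting defect $A$ into $\omega^1$ to obtain $\omega^2$, with $W^2$ and $G^2$. Again \eqref{eq.ct} holds for $G^2$.

Put $T^i=W^i-W^iG^iW^i$. The resolvent identity gives
\[
\scal{\psi,(T^2-T^1)\psi}=\scal{\psi^1,(W_A-W_AG^2W_A)\psi^1}.
\]
The operators $H_{\omega^2}$ and $H_A$ agree on $B_{h/2}(x_1)$. Also $\norm{H_A^{-1}}$ is bounded in terms of $R_0$, by Lemma \ref{lem.inv} and compactness. So on $\supp W_A$ the matrices $G^2$ and $H_A^{-1}$ differ by $O(e^{-\gamma h/4}+\delta_0/\gamma)$. The right hand side above therefore has modulus at least $e^{-2C_0h}/(2R_0)$.

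Hence $|\scal{\psi,T^i\psi}|\ge2e^{-L_0}$ for $i=1$ or $i=2$. We have $\norm{G^i}\le2/\gamma$, and $|\psi|\le e^{L_0}$ on $B^+$. By uniform continuity of $F$, \eqref{eq.move} holds whenever $\omega'$ is close enough to $\omega^i$ on $Z$, with a tolerance that depends only on $L_0$. Finally, balls of a fixed radius in $S$ have probability bounded below, by compactness.
\end{proof}

\section{A Wegner type estimate and continuity of the IDS}

We fix an energy $E\in[0,\delta_0]$ and set up a multiscale analysis in the spirit of \cite{FS}. Put
\[
\alpha=80d,\quad K=4\alpha,\quad L_n=L_{n-1}^\alpha,\quad\gamma_0=\gamma,\quad\gamma_n=\gamma_{n-1}(1-3/L_{n-1})\ge\gamma/2 .
\]

\begin{Def*}
A site $x$ is \emph{$n$-regular} if every function $u$ satisfies
\begin{equation}\label{eq.reg}
|u(x)|\le e^{L_n^{1/4}}\max_{B_{L_n}(x)}|(H_\omega-E)u|+e^{-\gamma_nL_n}\max_{B_{L_n+2}(x)}|u| .
\end{equation}
It is \emph{$0$-good} if $\omega$ is dense on $B_{L_0}(x)$. For $n\ge1$ it is \emph{$n$-good} if it is $n$-regular and the $(n-1)$-bad sites in $B_{2L_n}(x)$ can be covered by $K$ balls of radius $10L_{n-1}$. Here \emph{bad} means not good.
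\end{Def*}

By \eqref{eq.ct}, $0$-good sites are $0$-regular. Whether $x$ is $n$-good depends only on the variables in $B_{3L_n}(x)$. Let $p_n$ be the probability that a given site is $n$-bad.

\begin{thm}\label{thm.msa}
Assume \emph{(A1)--(A3)}. For $L_0$ large there is $\delta>0$ such that
\[
p_n\le L_n^{-4\alpha d-n}\qquad\text{for all }n\ge0\text{ and }E\in[E_0,E_0+\delta].
\]
\end{thm}

We first introduce the count of decaying solutions. Fix $n\ge1$ and write $\ell=L_{n-1}$ and $L=L_n$. Until the end of the proof of the theorem, ``good'' means $(n-1)$-good. Around a given center, which we take to be $0$, consider the layers
\[
Y_j=\{x:2j\ell\le|x|<2(j+1)\ell\}.
\]
Only layers inside $B_L(0)$ will be used. A layer is good if all its sites are. Let $\norm u_j$ be the $\ell^2$ norm of $u$ on $Y_j$, so that $\norm u_j\le L^d\max_{Y_j}|u|$.

Let $\cS_j$ be the space of functions on $Y_0\cup\dots\cup Y_{j+1}$ that solve $(H_\omega-E)u=0$ for $|x|\le2(j+2)\ell-3$. Define
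\[
\mathfrak q_j(u)=\norm u_{j+1}^2-\norm u_j^2 .
\]
Let $\nu_j$ be the maximal dimension of a subspace of $\cS_j$ on which $\mathfrak q_j$ is negative definite.

Put $\eta=e^{-\gamma\ell/3}$. If $j\ge1$ and $Y_j$ is good, then \eqref{eq.reg} gives
\[
\norm u_j\le\tfrac12\eta\,(\norm u_{j-1}+\norm u_{j+1})\qquad\text{for }u\in\cS_j .
\]
Therefore
\begin{equation}\label{eq.three}
\mathfrak q_j(u)<0\ \Rightarrow\ \norm u_j\le\eta\norm u_{j-1},\qquad
\mathfrak q_{j-1}(u)\ge0\ \Rightarrow\ \norm u_j\le\eta\norm u_{j+1}.
\end{equation}
In particular, $\nu_j\le\nu_{j-1}$ across a good layer.

Next, let $u\in\cS_j$ vanish at all bad sites of $Y_0\cup\dots\cup Y_j$. Applying \eqref{eq.reg} at a maximum of $|u|$ on this set, we get $\mathfrak q_j(u)\ge0$. Hence
\begin{equation}\label{eq.count}
\nu_j\le\#\{\text{bad sites in }Y_0\cup\dots\cup Y_j\}.
\end{equation}

The following lemma takes the place of spectral averaging. Let $\mathcal F_i$ be the $\sigma$-algebra generated by the variables in $Y_0\cup\dots\cup Y_{i+9}$.

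\begin{lem}\label{lem.trial}
There is $n_0$, depending on $L_0$ but not on $E$, such that the following holds for $n>n_0$. Let $i\ge1$ and $J=i+\ell^2$. Then the event
\[
\Omega_i=\{Y_i,\dots,Y_J\text{ are good and }\nu_J=\nu_i>0\}
\]
satisfies $\prob(\Omega_i\mid\mathcal F_i)\le1-\ell^{-3d}$.
\end{lem}

\begin{proof}
Fix the variables that generate $\mathcal F_i$. This fixes $\cS_i$ and $\nu=\nu_i$. We shall use the following observation twice.

\emph{Matching.} Let $\cD$ and $\cD'$ be $\nu$-dimensional subspaces of $\cS_J$ for two choices of the remaining variables. Suppose that $\mathfrak q_i$ is negative definite on $\cD'$. Then for every $u\in\cD$ there is $u'\in\cD'$ with $\mathfrak q_i(u'-u)\ge0$.

Indeed, the form $\mathfrak q_i(u'-u)$ on $\cD\oplus\cD'$ has at most $\nu$ negative eigenvalues. So it is nonnegative on a subspace of dimension $\nu$. This subspace meets $0\oplus\cD'$ trivially, and hence projects onto $\cD$.

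For $\omega\in\Omega_i$ choose a $\nu$-dimensional space $\cD(\omega)\subset\cS_J$ on which $\mathfrak q_J$ is negative definite. By \eqref{eq.three} its elements decrease by a factor $\eta$ from each of the layers $Y_i,\dots,Y_{J-1}$ to the next.

\emph{Step 1: a site that is known in advance.} We may assume that some choice $\omega^0$ of the remaining variables lies in $\Omega_i$. Fix $\psi^0\in\cD(\omega^0)$ with $\norm{\psi^0}_i=1$, and a site $x_*\in Y_i$ with $|\psi^0(x_*)|\ge L^{-d}$.

Now let $\omega\in\Omega_i$ be arbitrary. Matching gives $\psi\in\cD(\omega)$ with
\[
\norm{\psi-\psi^0}_i\le\norm{\psi-\psi^0}_{i+1}\le\eta(\norm\psi_i+1).
\]
Consequently
\begin{equation}\label{eq.psi}
|\psi(x_*)|\ge\tfrac12L^{-d},\qquad|\psi|\le2\text{ on }Y_i\cup\dots\cup Y_J,\qquad\norm\psi_J\le e^{-\ell^2}.
\end{equation}

\emph{Step 2: a peak that is far from bad sites on every scale.} Put $\eps_j=2^{-j}\gamma$. Using \eqref{eq.cone} in an outward direction, we find a site $x'$ beyond $Y_{i+19}$ with $|x'-x_*|\le C\ell$ and $|\psi(x')|\ge e^{-C\ell}$. Let $x_{n-1}$ maximize $|\psi(x)|e^{-\eps_{n-1}|x-x'|}$ over $Y_{i+20}\cup\dots\cup Y_J$.

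By \eqref{eq.psi}, $|x_{n-1}-x'|\le C\ell/\eps_{n-1}\le\ell^2/2$, so $x_{n-1}$ is far from $Y_J$. Take a direction $\xi$ with $\xi\cdot x_{n-1}=|x_{n-1}|$. The corresponding half ball of radius $\ell$ lies in the set over which we maximized. Thus $x_{n-1}$ is an $(n-1)$-good $(L_{n-1},\eps_{n-1})$-peak.

Suppose that $j\ge1$ and that $x_j$ is a $j$-good $(L_j,\eps_j)$-peak with direction $\xi$. Put $s=\sqrt{L_j}$ and $t(x)=\xi\cdot(x-x_j)$. The $(j-1)$-bad sites of $B_{2L_j}(x_j)$ lie in $K$ balls of radius much smaller than $s$. So there is $t_0\in[s,10Ks]$ such that none of them satisfies $t_0-s\le t\le t_0+2s$. Let $x_{j-1}$ maximize
\[
|\psi(x)|e^{-2\eps_j|x-x_j|}\quad\text{over }\{x\in B_{L_j}(x_j):t_0\le t(x)\le t_0+s\}.
\]
By \eqref{eq.cone} the maximum is at least $e^{-Cs}|\psi(x_j)|$. Since $x_j$ is a peak, it follows that $|x_{j-1}-x_j|\le Cs/\eps_j\le L_j/2$. Hence $x_{j-1}$ is an $(L_{j-1},\eps_{j-1})$-peak, with whichever of the directions $\pm\xi$ points to the middle of the slab. All sites of $B_s(x_{j-1})$ are $(j-1)$-good.

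This descent ends with an $(L_0,\gamma)$-peak $x_0$ beyond $Y_{i+18}$, and $|x_0-x_j|\le L_j$ for all $j$. With $D_j=\sqrt{L_{j+1}}/4$ we have
\begin{equation}\label{eq.spot}
\begin{gathered}
|x_0-x_*|\le\ell^2,\qquad|\psi(x_0)|\ge e^{-C\ell},\\
\text{all sites of }B_{2D_j}(x_0)\text{ are $j$-good for }0\le j\le n-2 .
\end{gathered}
\end{equation}
So Lemma \ref{lem.local} applies with $U=B_{D_0}(x_0)$. The set $Z$ that is resampled contains none of the variables we have fixed.

\emph{Step 3: if $\omega'$ satisfies \eqref{eq.move}, then $\nu_J(\omega')<\nu$.} Suppose instead that $\mathfrak q_J$ is negative definite on a $\nu$-dimensional space $\cD'\subset\cS_J(\omega')$. Consider $u\in\cD(\omega)$ and $u'\in\cD'$ such that $w=u'-u$ satisfies $\mathfrak q_i(w)\ge0$. Let $M$ be the maximum of $|w|$ on $Y_{i+1}\cup\dots\cup Y_J$. On the two adjacent layers we have
\[
\norm w_i\le\norm w_{i+1}\le L^dM,\qquad\norm w_{J+1}\le\norm u_J+\norm{u'}_J\le2\norm u_J+L^dM .
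\]
Moreover, $(H_\omega-E)w=-Wu'$ is supported in $B_{L_0}(x_0)$. For $0\le j\le n-2$ we iterate $j$-regularity in $B_{2D_j}(x_0)$ and obtain
\begin{equation}\label{eq.sphere}
|w(x)|\le e^{-\gamma D_j/4}M\qquad\text{if }\bigl||x-x_0|-D_j\bigr|\le4 .
\end{equation}

Let $x\in Y_{i+1}\cup\dots\cup Y_J$ lie outside $U$. Take the largest $j\le n-2$ with $|x-x_0|>D_j$. Then $x$ is $(j+1)$-good. Apply \eqref{eq.reg} at $x$ on the scale $j+1$ to the function that equals $w$ outside $B_{D_j}(x_0)$ and vanishes inside. By \eqref{eq.sphere}, the first term of \eqref{eq.reg} is at most
\[
C\exp\bigl(L_{j+1}^{1/4}-\gamma D_j/4\bigr)M\le M/4 .
\]
The second term is at most $M/4+\norm u_J$. Indeed, the layers $Y_i$ and $Y_{J+1}$ can enter it only when $j+1=n-1$, and then they carry a factor of at most $e^{-\gamma\ell/2}$. Thus $|w(x)|\le M/2+\norm u_J$.

On $U$ we use the equation $(H_{\omega'}-E)w=-Wu$. The boundary values are controlled by \eqref{eq.sphere} with $j=0$, and $\norm{G'}\le L_0$. Altogether we obtain
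\begin{equation}\label{eq.w}
\max_U|w+G'Wu|\le e^{-L_0^2}M,\qquad M\le2\norm{G'Wu}+2\norm u_J .
\end{equation}

For $u=0$ this gives $\norm{u'}_J=0$, and hence $u'=0$. So $\mathfrak q_i$ is negative definite on $\cD'$, and matching provides $u'=\psi'$ for $u=\psi$.

As $x_0$ is a peak, $\sum_x|W\psi(x)|\le e^{L_0/2}|\psi(x_0)|$. By \eqref{eq.psi}, \eqref{eq.spot} and \eqref{eq.w} we get $M\le e^{L_0}|\psi(x_0)|$, and then
\[
|\scal{\psi,W\psi'}-\scal{\psi,(W-WG'W)\psi}|\le e^{-2L_0}\psi(x_0)^2 .
\]
On the other hand, Green's formula on a ball whose boundary lies in the middle of $Y_J$ gives
\[
|\scal{\psi,W\psi'}|\le C\norm\psi_J\norm{\psi'}_J\le e^{-\ell^2/2}\le e^{-2L_0}\psi(x_0)^2 .
\]
These two bounds contradict \eqref{eq.move}.

\emph{Step 4: conclusion.} There are at most $C\ell^{2d}$ sets $Z(x_0,\xi)$ with $|x_0-x_*|\le\ell^2$ that avoid the fixed variables, and this family does not depend on $\omega$. For each $\omega\in\Omega_i$, resampling one of these sets leads out of $\Omega_i$ with probability at least $p_*$. Resampling a given set preserves the conditional law. So $P=\prob(\Omega_i\mid\mathcal F_i)$ satisfies
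\[
p_*P\le C\ell^{2d}(1-P).
\]
For large $n$ this gives the claim.
\end{proof}

Here is the resulting Wegner type estimate.

\begin{cor}\label{cor.wegner}
For $n>n_0$, $i\ge1$ and $j=i+\ell^{6d+2}$,
\[
\prob\{Y_i,\dots,Y_j\text{ are good},\ \nu_i\le\ell^{d+1},\ \nu_j>0\}\le e^{-\ell}.
\]
\end{cor}

\begin{proof}
On this event the count is nonincreasing. So at most $\ell^{d+1}$ of the events $\Omega_{i+m\ell^2}$, $0\le m<\ell^{6d}$, fail to occur, and at least $\ell^{4d}$ consecutive ones do occur. Since $\Omega_{i'}\in\mathcal F_{i'+\ell^2}$, the probability is at most $\ell^{6d}(1-\ell^{-3d})^{\ell^{4d}}\le e^{-\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.msa}]
Take $L_0$ large, then $n_0$ from Lemma \ref{lem.trial}, and then $\delta=\min\{\delta_0,1/(2L_{n_0})\}$. The case $n=0$ follows from \eqref{eq.hole}, since $d\ge2$.

Let $n\ge1$ and fix $x$. Outside an event of probability $(CL^dp_{n-1})^K$, there are no $K$ bad sites in $B_{2L}(x)$ with mutual distances above $10\ell$. The bad sites are then covered by $K$ balls of radius $10\ell$, and there are at most $\ell^{d+1}$ of them.

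Let $a=C_1/\gamma$ with a large constant $C_1$, and let $y\in B_L(x)$. Each of the $K$ balls meets at most two of the annuli
\[
\{z:r\le|z-y|<ar\},\qquad r=\ell^{8d}a^m,\quad0\le m\le2K .
\]
So one of these annuli consists of good sites. Our choice of parameters gives $ar+2\le L^{1/8}$. Consider layers centered at $y$. Let $Y_i$ be the first one inside this annulus and put $j=i+\ell^{6d+2}$. Then $Y_j\subset B_{2r}(y)$.

We claim that with high probability $\nu_j=0$ for all $y$. For $n>n_0$, \eqref{eq.count} and Corollary \ref{cor.wegner} show that this fails with probability at most $CL^de^{-\ell}$.

For $n\le n_0$ we use \eqref{eq.gap} and \eqref{eq.hole}. They give $H_{\omega,B_{2L}(x)}\ge1/L$ outside an event of probability $CL^d\exp(-c\log^dL)$. If $\mathfrak q_j(u)<0$ for some $u\in\cS_j$, we cut $u$ off in the middle of $Y_j$. By \eqref{eq.three} the result $\tilde u\ne0$ satisfies $\norm{(H_\omega-E)\tilde u}\le C\eta\norm{\tilde u}$. This is impossible, since $E\le1/(2L)$.

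Assume now that $\nu_j=0$ for all $y$. If $(H_\omega-E)u=0$ on $B_{ar}(y)$, then $|u(y)|\le e^{Cr}\norm u_j$ by \eqref{eq.cone}. By \eqref{eq.three}, $u$ grows by a factor $1/\eta$ in each further layer of the annulus beyond $Y_{j+1}$. For large $C_1$ this gives $|u(y)|\le\frac12\max_{B_{ar+2}(y)}|u|$.

The inhomogeneous equation on $B_{ar}(y)$ can be solved by recursion in the first coordinate, at the cost of a factor $e^{Car}$. So every function $u$ satisfies
\begin{equation}\label{eq.screen}
|u(y)|\le e^{CL^{1/8}}\max_{B_{ar}(y)}|(H_\omega-E)u|+\tfrac12\max_{B_{ar+2}(y)}|u| .
\end{equation}
Starting at $x$, apply \eqref{eq.reg} on the scale $n-1$ at good sites and \eqref{eq.screen} at bad sites. Each time, move to a site where the maximum of $|u|$ is attained. Stop on leaving $B_{L-L^{1/8}}(x)$.

Every step gains a factor of at most $1/2$. So the source terms sum to at most $e^{L^{1/4}}\max_{B_L(x)}|(H_\omega-E)u|$, and a walk that never stops leaves no remainder. Steps from bad sites stay within $K$ balls of radius $2L^{1/8}$. A walk that stops therefore makes at least
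\[
\frac{L-CL^{1/8}}{\ell+2}\ge\Bigl(1-\frac3\ell\Bigr)\frac L\ell
\]
steps from good sites, and each of them gains $e^{-\gamma_{n-1}\ell}$. Hence $x$ is $n$-regular, and thus $n$-good.

We have shown that
\[
p_n\le(CL^dp_{n-1})^K+CL^d\exp(-c\log^dL).
\]
Let $q=4\alpha d+n-1$. If $p_{n-1}\le\ell^{-q}$, the first term is at most $\ell^{-qK/2}=L^{-2q}$. Since $n\le\log\log L$, the sum is at most $L^{-q-1}$.
\end{proof}

\begin{cor}
Assume \emph{(A1)--(A3)}. For every $q$ there is $C_q$ such that
\[
N(E+\eps)-N(E-\eps)\le C_q|\log\eps|^{-q}\qquad\text{for }E\in[E_0,E_0+\delta],\ 0<\eps<\tfrac12 .
\]
\end{cor}

\begin{proof}
For small $\eps$ choose $n$ with $\sqrt{L_n}\le|\log\eps|<\sqrt{L_{n+1}}$. Let $u=P_{[E-\eps,E+\eps]}(H_\omega)\chi_{\{0\}}$. If $0$ is $n$-regular, then \eqref{eq.reg} gives $u(0)\le e^{-\sqrt{L_n}/2}$. In any case $u(0)\le1$. Now take expectations and use Theorem \ref{thm.msa}.
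\end{proof}

\section{Localization for arbitrary disorder}

\begin{thm}\label{thm.loc}
Assume \emph{(A1)--(A2)}, and let $E_0$ be a fluctuation boundary. Equivalently, assume that $\liminf_{\eps\downarrow0}\eps^{-d/2}N(E_0+\eps)=0$. Then there is an interval $I=[E_0,E_1]$ with $E_1>E_0$ in which the spectrum of $H_\omega$ is almost surely pure point, with exponentially decaying eigenfunctions. Moreover, for every $p>0$,
\[
\mathbb E\Bigl\{\sup_{|f|\le1}\bigl\lVert|X|^pf(H_\omega)P_I(H_\omega)\chi_{\{0\}}\bigr\rVert\Bigr\}<\infty ,
\]
where the supremum is over complex Borel functions.
\end{thm}

\begin{proof}
We eliminate the energy along the lines of \cite{BK,GK}. Let $I=[0,\delta/2]$, $L=L_n$ and $\ell=L_{n-1}$. Let $\mathcal A_n$ be the event that both of the following hold.
\begin{enumerate}[(i)]
\item For each energy in a fixed net in $I$ of mesh $e^{-2\ell^{1/4}}$, the $(n-1)$-bad sites of $B_L(0)$ can be covered by $\ell$ balls of radius $10\ell$.
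\item For each eigenvalue of $H_{\omega,B_L(0)}$ in $[0,\delta]$, all sites with $2L\le|x|\le8L_{n+1}$ are $(n-1)$-good at this energy.
\end{enumerate}
The eigenvalues in (ii) are independent of the variables that decide whether these sites are good. Hence
\[
\prob(\mathcal A_n^c)\le Ce^{2\ell^{1/4}}(CL^dp_{n-1})^\ell+CL^dL_{n+1}^dp_{n-1}.
\]
By Theorem \ref{thm.msa} this is $O(L_{n+1}^{-q})$ for every $q$.

Let $n$ be large and $\omega\in\mathcal A_n$. Suppose that $H_\omega\psi=E\psi$ with $E\in I$ and $|\psi(x)|\le(1+|x|)^d$. By (i), $B_L(0)$ contains an annulus of width $L/(3\ell)$ around $0$ that is good at the nearest energy of the net. At each of its sites, \eqref{eq.reg} gains a factor $1/2$ for $\psi$. Iterating, we get $|\psi|\le e^{-3\sqrt L}$ in the middle of the annulus. Cutting $\psi$ off there gives
\[
|\psi(0)|\,\dist\bigl(E,\sigma(H_{\omega,B_L(0)})\bigr)\le e^{-2\sqrt L}.
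\]
If $|\psi(0)|\ge e^{-\sqrt L}$, then $E$ lies within $e^{-\sqrt L}$ of one of the eigenvalues in (ii). Then \eqref{eq.reg} gains a factor $2e^{-\gamma\ell/2}$ at each site in (ii). Iterating once more, we arrive at the alternative
\begin{equation}\label{eq.alt}
|\psi(0)|<e^{-\sqrt{L_n}}\qquad\text{or}\qquad|\psi(x)|\le e^{-\gamma|x|/6}\ \text{ for }4L_n\le|x|\le4L_{n+1}.
\end{equation}

Almost surely $\mathcal A_n$ occurs for all large $n$, and the same is true with any other site in place of the origin. Spectrally almost every energy has a nonzero generalized eigenfunction that is $O((1+|x|)^d)$. Apply \eqref{eq.alt} around a site where this function does not vanish. It follows that the function decays exponentially. This proves the first assertion.

Let $(\varphi_m)$ be an orthonormal basis of eigenfunctions for the range of $P_I(H_\omega)$. Put $s_m=\norm{(1+|X|)^{-d}\varphi_m}$, so that $\sum_ms_m^2\le C$. We apply \eqref{eq.alt} to $\varphi_m/s_m$. On $\mathcal A_n$, and for $4L_n\le|x|\le4L_{n+1}$, this gives
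\[
\sum_m|\varphi_m(0)\varphi_m(x)|\le Ce^{-\sqrt{L_n}/2}.
\]
Outside $\mathcal A_n$ the sum is at most $1$. Its expectation therefore decays faster than any power of $|x|$. The sum dominates $|f(H_\omega)P_I(H_\omega)(x,0)|$ for all $|f|\le1$, and the second assertion follows.
\end{proof}

\begin{cor}
Let $d\ge2$. Let $v_j$, $j\in\Z^d$, be i.i.d.\ real random functions on $\Z^d$ that are uniformly bounded and supported in a fixed finite set. Suppose that their law is not a point mass. Then the operator with potential \eqref{eq.alloy} is exponentially and dynamically localized near the bottom and near the top of its spectrum.
\end{cor}

\begin{proof}
Let $S$ be the support of the law. Then (A1) and (A2) hold. Choose $v\in S$ with maximal sum $e=\sum_xv(x)$. The constant configuration $v$ has potential $e$ and ground state energy $e$.

Now replace $v$ by another element of $S$ on a sparse sublattice. The potential becomes periodic and nonconstant, with mean at most $e$. The constant function is no longer an eigenfunction, so the ground state energy is strictly smaller than $e$. This proves (A3).

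Multiplication by $(-1)^{x_1+\dots+x_d}$ transforms $H_\omega$ into $4d-(-\Delta-V_\omega)$. This gives the statement at the top of the spectrum.
\end{proof}

\begin{rems*}
\begin{enumerate}[(1)]
\item For $v_j=\omega_j\chi_{\{0\}}$ one recovers localization near the edge for the Anderson--Bernoulli model \cite{DS,LZ,LLZ}. The only lower bound on solutions used in the multiscale analysis above is \eqref{eq.cone}.
\item The proof does not identify $E_0$ or the minimizing configurations. As it uses compactness, it gives no bound on the length of $I$.
\item The condition $d\ge2$ is already used in Section 1. In one dimension, non-monotone models can have a large density of states at the bottom of the spectrum even though the ground state energy is mobile, see \cite{BaLS}.
\item The lattice enters through \eqref{eq.march}, \eqref{eq.cone} and Lemma \ref{lem.green}(c). We do not prove the analogue of Theorem \ref{thm.loc} in the continuum, or for the inhomogeneous backgrounds allowed in \cite{BLS}.
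\end{enumerate}
\end{rems*}

\end{document}
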